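\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bL}{\mathbf L}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Disorder chaos in symmetric Gaussian spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two spin glasses whose Gaussian Hamiltonians have correlation $t<1$ are expected to have an asymptotically deterministic overlap. With an external field, this has been proved for particular mean-field models by way of the Parisi formula. We show that it follows from symmetry alone. For any Gaussian Hamiltonian that is invariant under a quasirandom group action, and at any temperature, the overlap is asymptotically determined by the orbits of the two configurations. For mean-field models with compact spins, several species and possibly nonconvex interactions, we deduce that disorder chaos holds if and only if the empirical distribution of the spins is self-averaging. For these models, and for transitive actions, the free energy is either superconcentrated or asymptotically Gaussian. No formula for the free energy is used.
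\end{abstract}

\keywords{Disorder chaos, spin glass, nonconvex model, central limit theorem, Wiener chaos, quasirandom group}
\subjclass[2020]{60K35, 82B44, 60G15}
\maketitle

\section{Introduction and main results}

A spin glass is called chaotic if a slight change of its couplings rearranges the whole Gibbs state. In the theories of Fisher and Huse \cite{FH} and of Bray and Moore \cite{BM}, this is a general feature of frustrated random systems. The rigorous results have depended much more on the model. This paper proves a general statement for Gaussian disorder. We first describe the systems to which it applies.

A \emph{Gaussian spin system} consists of a compact metric space $\Sigma$, a nonzero finite Borel measure $\nu$ on $\Sigma$, and a continuous map $\varphi:\Sigma\to\R^n$. For a standard Gaussian vector $g\in\R^n$, its free energy and Gibbs measure are
\[
F(g)=\log\int e^{g\cdot\varphi(\sigma)}\,\nu(d\sigma),\qquad
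G_g(d\sigma)=e^{g\cdot\varphi(\sigma)-F(g)}\,\nu(d\sigma).
\]
The inverse temperature is absorbed in $\varphi$. External fields, ferromagnetic terms and constraints are absorbed in $\nu$. Every Gaussian Hamiltonian on a finite set has this form.

To formulate the chaos problem, take two systems $(\Sigma_j,\nu_j,\varphi_j)$, $j=1,2$, with the same $n$. They may be identical. Let $g^1,g^2$ be jointly Gaussian standard vectors with $E\,g^1\otimes g^2=t\,\mathrm{Id}$, where $0\le t<1$. Given $(g^1,g^2)$, sample $\sigma^1$ and $\sigma^2$ independently from the Gibbs measures of the first system at $g^1$ and of the second at $g^2$. Let $\psi_j$ be a continuous map from $\Sigma_j$ to the unit ball of a Euclidean space $\cH$. The \emph{overlap} is
\begin{equation}\label{overlap}
R=\ip{\psi_1(\sigma^1)}{\psi_2(\sigma^2)}.
\end{equation}
For Ising spins, $\psi_j(\sigma)=\sigma/\sqrt N$ gives the usual overlap. All these objects depend on a parameter $N$, and $E$ denotes expectation over all randomness. Disorder chaos is the assertion that $R-ER\to0$ for every $t<1$. At $t=1$ this fails when replica symmetry is broken.

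For the Sherrington--Kirkpatrick (SK) model without external field, disorder chaos was proved by Chatterjee \cite{Cha09}. The limit of $R$ is then zero. With an external field the limit is nontrivial. This case was settled by Chen \cite{Chen13}, who used Guerra's bound for two coupled systems and the structure of the Parisi measure. The method was extended to other Ising mixtures \cite{Chen14}, to spherical models \cite{CHHS}, and to ground states \cite{CS,CHL}. Chen, Dey and Panchenko \cite{CDP} deduced from it a central limit theorem for the free energy. Eldan \cite{Eldan} treated odd interactions at zero field, using the Parisi formula as a black box. See \cite{CP} for an approach through the Ghirlanda--Guerra identities, \cite{CKS} for short-range and diluted models, and \cite{AL2} for recent progress on chaos in temperature. For nonconvex models the limit of the free energy was obtained only recently \cite{BoM,Ho}. We know of no earlier proof of disorder chaos for general nonconvex or vector models with external field.

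Our only assumption is a symmetry. Suppose that a compact group $\Gamma=\Gamma_N$ acts continuously on each $\Sigma_j$, preserving $\nu_j$, and acts orthogonally on $\R^n$ and $\cH$, in such a way that
\[
\varphi_j(\gamma\sigma)=\gamma\varphi_j(\sigma),\qquad \psi_j(\gamma\sigma)=\gamma\psi_j(\sigma).
\]
Let $D_N(k)$ be the smallest dimension of a nontrivial real irreducible representation of $\Gamma$ that occurs both in $\cH\otimes(\R^n)^{\otimes k}$ and in one of the spaces $L^2(\nu_j)$. If there is none, put $D_N(k)=\infty$. Borrowing the term from Gowers \cite{Gow}, we call the action \emph{quasirandom} if
\begin{equation}\label{Q}
\lim_{N\to\infty}D_N(k)=\infty\qquad\text{for every fixed }k\ge0 .
\end{equation}

\begin{theorem}\label{thm1}
If \eqref{Q} holds, then for every $0\le t<1$,
\[
\lim_{N\to\infty}E\bigl|R-E[R\mid \Gamma\sigma^1,\Gamma\sigma^2]\bigr|=0 .
\]
In particular, if $\Gamma$ acts transitively on $\Sigma_1$ and $\Sigma_2$, then $\Var R\to0$.
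\end{theorem}

There is no restriction on the size of $\varphi_j$. For finite $\Sigma_j$ the theorem therefore also holds for ground states: let the inverse temperature tend to infinity fast enough with $N$. Some condition like \eqref{Q} is needed, as the example $\Sigma_j=\{-1,1\}$, $\varphi_j(\sigma)=\psi_j(\sigma)=\sigma$ shows.

Condition \eqref{Q} is usually immediate. It holds for spherical models, with any number of species, because nontrivial representations of $SO(m)$ have dimension at least $m$ when $m\ge5$. It also holds for the Edwards--Anderson model with a centered Gaussian field on any vertex-transitive graphs $(V,\mathsf E)$ with $|V|\to\infty$, for both the site and the link overlap. There $\Gamma$ is generated by spin flips and graph automorphisms. A representation counted in $D_N(k)$ is spanned by the images of a monomial $\prod_{x\in A}\sigma_x$ with $1\le|A|\le2k+2$, so its dimension is at least $|V|/(2k+2)$.

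Our main application is to mean-field models. Divide the sites $\{1,\dots,N\}$ into a fixed number of species $I_s$, each of size at least $\lambda N$ for a fixed $\lambda>0$. A spin of species $s$ takes values in a compact metric space $S_s$. Let $S$ be the disjoint union of these spaces, and let $\Gamma$ be the group of permutations of the sites that preserve the species. The Hamiltonian is
\begin{equation}\label{MF}
g\cdot\varphi(\sigma)=\sum_{p\le p_0}\sum_{\ell\le \ell_0}N^{-(p-1)/2}
\sum_{i_1,\dots,i_p\le N}g_{i_1,\dots,i_p;\ell}\,f_{p,\ell}(\sigma_{i_1},\dots,\sigma_{i_p}),
\end{equation}
where the $f_{p,\ell}:S^p\to\R$ are fixed Lipschitz functions. The measure $\nu$ is any $\Gamma$-invariant measure. This class contains the finite mixed $p$-spin models, even or odd, the bipartite and all other multi-species SK models, and the Potts, Ghatak--Sherrington, XY and Heisenberg spin glasses, with arbitrary species-dependent fields. The two coupled systems may have different $f_{p,\ell}$ and $\nu$. Put
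\[
L(\sigma)=\frac1N\sum_{i\le N}\delta_{\sigma_i},\qquad
\bL=\frac1N\sum_{i\le N}\delta_{(\sigma_i^1,\sigma_i^2)} .
\]
Every site overlap is an integral against $\bL$. We call a sequence of random probability measures \emph{self-averaging} if the variance of the integral of every continuous function tends to zero.

\begin{theorem}\label{thm2}
For two models of the form \eqref{MF} and any $0\le t<1$, the measure $\bL$ is self-averaging if and only if $L(\sigma^1)$ and $L(\sigma^2)$ are.
\end{theorem}

For Ising spins, this says that the only obstruction to disorder chaos is a magnetization that fails to concentrate. The next result concerns the fluctuations of a single system.

\begin{theorem}\label{thm3}
Let $s_N=\max|\varphi|>0$ and $v_N=\Var F/s_N^2$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\Gamma$ acts transitively on $\Sigma$, and \eqref{Q} holds with $\psi=\varphi/s_N$.
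\item[(b)] The model has the form \eqref{MF}, $\liminf s_N^2/N>0$, and $L(\sigma)$ is self-averaging.
\end{enumerate}
Then for every $\theta\in\R$,
\[
E\exp\bigl(i\theta(F-EF)/s_N\bigr)-\exp(-\theta^2v_N/2)\longrightarrow0 .
\]
In particular, if $\liminf v_N>0$, then $(F-EF)/\sqrt{\Var F}$ converges in law to a standard Gaussian variable.
\end{theorem}

The Poincar\'e inequality gives $v_N\le1$, and $v_N\to0$ is superconcentration \cite{Cha14}. So along subsequences the free energy is either superconcentrated or Gaussian. Since $\Var F\ge|E\varphi(\sigma)|^2$, the second case occurs whenever $|E\varphi(\sigma)|$ is comparable to $s_N$. In case (a) with $\Sigma$ finite, the same dichotomy holds for the ground state energy $\max_\sigma g\cdot\varphi(\sigma)$.

The self-averaging hypothesis holds for most external fields. Let $S$ be finite, and let the two systems be the same. For $h\in\R^S$, multiply $\nu$ by $\exp\sum_i h(\sigma_i)$, write $F_h$ for the free energy, and put $p_N(h)=N^{-1}E(F_h-F_0)$.

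\begin{corollary}\label{cor1}
If $p_N$ converges near $h$ to a function that is differentiable at $h$, then $L(\sigma)$ and $\bL$ are self-averaging at $h$. Without any assumption, $\int_K E\|\bL-E\bL\|_1\,dh\to0$ for every compact $K\subset\R^S$ and every $t<1$.
\end{corollary}

For multi-species Ising models with convergent species proportions, convex or not, the limit of $p_N$ exists \cite{BoM} and is convex in $h$. Disorder chaos and Theorem \ref{thm3} therefore hold at every temperature and almost every field. For one-species mixtures they hold at every field. Indeed, the Parisi formula \cite{Pan} writes the limit as an infimum of functions whose second derivative in the field is at most one. The limit is thus semiconcave as well as convex, hence differentiable.

We should also say what is not proved here. Our results give no rate of convergence. For the models of \cite{Chen13}, that paper proves more: it gives an exponential bound, allows general random fields, and locates the overlap through the Parisi measure.

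The proof separates the part of $\psi(\sigma)$ that survives noise from the rest. We show that the surviving part is a linear combination of vector polynomials $u_a(g)$ whose Jacobians have vanishing operator norm. The coefficients of this combination are asymptotically functions of $\sigma$ alone. The $u_a$ span finite-dimensional invariant spaces, so \eqref{Q} forces these functions to be constant on orbits.

Two ingredients come from earlier work. The first is that the law of $g$ given $\sigma$ is strongly log-concave. Aronow and Lopatto \cite{AL1} used this together with a transitive symmetry, and Boursier and Mourrat \cite{BoM} used it on slices of fixed magnetization. In both papers it controls overlaps in a system enriched by an auxiliary field. The second is the decomposition of Gaussian polynomials into regular pieces. For scalar polynomials this is due to De and Servedio \cite{DS}; see also \cite{HMP} and the ultraproduct treatment in \cite{Jones}. We prove the vector version that we need.

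Section \ref{sec2} states three propositions and derives the results above from them. Section \ref{sec3} contains the Gaussian estimates. The propositions are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\section{Methodology}\label{sec2}

Fix a nonprincipal ultrafilter on the integers. Except in the proofs of Theorem \ref{thm3} and Corollary \ref{cor1}, limits in $N$ are taken along it. This loses nothing, because a bounded sequence that tends to zero along every such ultrafilter tends to zero. The \emph{ultraproduct} of Hilbert spaces $\mathcal E_N$ is the space of bounded sequences $(V_N)$, modulo null sequences, with inner product $\lim\ip{V_N}{V_N'}$. It is a Hilbert space. We use the same letter for an element and for a sequence that represents it.

Write $\Sym^k$ for the symmetric tensors in $(\R^n)^{\otimes k}$, and $|\cdot|$ for the Euclidean norm of a tensor. Let $H_k(g)=\nabla_z^k e^{z\cdot g-|z|^2/2}|_{z=0}$. For a Euclidean space $\mathcal E$ and a \emph{kernel} $V\in\mathcal E\otimes\Sym^k$, define the $\mathcal E$-valued polynomial
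\[
I(V)(g)=(k!)^{-1/2}\ip{V}{H_k(g)} .
\]
Every square integrable function of $g$ is an orthogonal sum $\sum_kI(V_k)$. For kernels of degrees $k$ and $l$,
\begin{equation}\label{noise}
E\ip{I(V)(g^1)}{I(V')(g^2)}=\mathbf 1_{k=l}\,t^k\ip{V}{V'},\qquad
E[I(V)(g^2)\mid g^1]=t^kI(V)(g^1).
\end{equation}
Let $\cK_k$ be the ultraproduct of the spaces $\cH\otimes\Sym^k$. For $U\in\cK_k$ we write $u=I(U)$.

\begin{definition}
An element $U\in\cK_k$ is \emph{regular} if $\lim\ip{U}{A\otimes B}=0$ for every $0\le r<k$ and all bounded sequences $A\in\cH\otimes\Sym^r$ and $B\in\Sym^{k-r}$. The regular elements form a closed subspace $\cR_k$, and $\cR_0=\cK_0$.
\end{definition}

For $j=1,2$ put
\[
X_{j,U}=\ip{\psi_j(\sigma^j)}{u(g^j)},\qquad
x_{j,U}(\sigma)=E[X_{j,U}\mid\sigma^j=\sigma],
\]
and define a bounded quadratic form on $\cR_k$ by
\begin{equation}\label{q}
q(U)=\sum_{j=1,2}\lim E\,x_{j,U}(\sigma^j)^2 .
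\end{equation}
The first proposition is valid for arbitrary Gaussian spin systems. It uses no symmetry.

\begin{proposition}\label{prop1}
On each $\cR_k$, the form $q$ is given by a nonnegative trace class operator. Choose orthonormal bases of all its eigenspaces with positive eigenvalue, for all $k$, and list their elements as $U_a\in\cR_{k_a}$, $a=1,2,\dots$. Then for every $0\le t<1$,
\begin{equation}\label{expansion}
\lim_{m\to\infty}\lim_N E\Bigl|R-\sum_{a\le m}t^{k_a}\,x_{1,U_a}(\sigma^1)\,x_{2,U_a}(\sigma^2)\Bigr|=0 .
\end{equation}
\end{proposition}

The list may be finite or empty. The symmetry enters through the next statement.

\begin{proposition}\label{prop2}
If \eqref{Q} holds, each $U_a$ can be represented by a sequence of $\Gamma$-invariant kernels.
\end{proposition}

A mean-field model has many orbits, so we need to compare nearby ones. In the last proposition we consider one system and omit $j$.

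\begin{proposition}\label{prop3}
Consider a model of the form \eqref{MF}. Let $\cH=\R^N$ and $\psi(\sigma)=N^{-1/2}(f(\sigma_i))_{i\le N}$, where $f$ is Lipschitz and $|f|\le1$. If $U\in\cR_k$ is represented by invariant kernels and $L(\sigma)$ is self-averaging, then $\Var x_U(\sigma)\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
The pair $(\gamma\sigma^j,\gamma g^j)$ has the same law as $(\sigma^j,g^j)$, and $I(\gamma U)(g)=\gamma I(U)(\gamma^{-1}g)$. Hence
\begin{equation}\label{equiv}
x_{j,\gamma U}(\sigma)=x_{j,U}(\gamma^{-1}\sigma).
\end{equation}
Take the invariant representatives of Proposition \ref{prop2}. The sum in \eqref{expansion} is then a function $Y$ of the two orbits. For every such $Y$ we have $E|R-E[R\mid\Gamma\sigma^1,\Gamma\sigma^2]|\le2E|R-Y|$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The measures $L(\sigma^j)$ are the marginals of $\bL$, so the condition is necessary. For sufficiency, by the Stone--Weierstrass theorem it is enough to consider $R=\int f_1\otimes f_2\,d\bL$ with $f_j$ Lipschitz and $|f_j|\le1$. This is \eqref{overlap} with $\psi_j$ as in Proposition \ref{prop3}.

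We check \eqref{Q}. The group $\Gamma$ permutes the coordinates of $\cH\otimes(\R^n)^{\otimes k}$, and each coordinate involves at most $kp_0+1$ sites. For large $N$, each coordinate is thus fixed by a transposition within any given species. So the sign representation of a factor of $\Gamma$ does not occur. Every other nontrivial irreducible representation of the symmetric group on $m\ge5$ letters has dimension at least $m-1$. Hence $D_N(k)\ge\lambda N-1$ for large $N$.

By Propositions \ref{prop2} and \ref{prop3}, each factor in \eqref{expansion} differs from a bounded deterministic sequence by a term tending to zero in $L^2$. Therefore $E|R-ER|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The passage from chaos to a central limit theorem follows \cite{CDP}. Couple two copies of the system, and let $R_t=\varphi(\sigma^1)\cdot\varphi(\sigma^2)/s_N^2$. In case (a), $E|R_t-ER_t|\to0$ for $t<1$ by Theorem \ref{thm1}. In case (b) the same holds by Theorem \ref{thm2}, because $\varphi(\sigma^1)\cdot\varphi(\sigma^2)/N$ is a fixed weakly continuous function of $\bL$. Thus $\varepsilon_N=\int_0^1E|R_t-ER_t|\,dt\to0$.

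Let $W=(F-EF)/s_N$ and $\chi(\theta)=Ee^{i\theta W}$. Recall that $\nabla F(g)=\int\varphi\,dG_g$, and that
\[
\operatorname{Cov}(A,B)=\int_0^1E\,\nabla A(g^1)\cdot\nabla B(g^2)\,dt
\]
for smooth Lipschitz functions $A,B$. This gives $v_N=\int_0^1ER_t\,dt$ and
\[
\chi'(\theta)=-\theta\int_0^1E\bigl[e^{i\theta W(g^1)}R_t\bigr]dt .
\]
So $|\chi'(\theta)+\theta v_N\chi(\theta)|\le|\theta|\varepsilon_N$. Integrating, we get $|\chi(\theta)-e^{-\theta^2v_N/2}|\le\theta^2\varepsilon_N/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $p$ be the limit of $p_N$. Fix $a\in S$ and $\varepsilon>0$, and put $m=\partial_ap(h)$. For $\delta>0$, the Gibbs probability that $L(\sigma)(\{a\})\ge m+\varepsilon$ is at most
\[
\exp\bigl(F_{h+\delta\mathbf 1_a}-F_h-\delta N(m+\varepsilon)\bigr).
\]
Each free energy has variance $O(N)$. The exponent divided by $N$ therefore converges in probability to $p(h+\delta\mathbf 1_a)-p(h)-\delta(m+\varepsilon)$, which is negative for small $\delta$. The lower tail is treated in the same way. So $L(\sigma)$ is self-averaging, and Theorem \ref{thm2} applies.

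The functions $p_N$ are convex, uniformly Lipschitz, and zero at the origin. Every subsequence thus has a further subsequence along which they converge, and the limit is differentiable almost everywhere. The last assertion follows from the first one and dominated convergence.
\end{proof}

\section{Preliminary results}\label{sec3}

For a Gaussian spin system and $a\in\R^n$, define
\begin{equation}\label{Qa}
Q_a(dg)=\exp\bigl(a\cdot g-F(g)-|g|^2/2-\Lambda(a)\bigr)\,dg,
\end{equation}
where $\Lambda(a)$ makes $Q_a$ a probability measure.

\begin{lemma}\label{lem1}
The conditional law of $g$ given the Gibbs sample $\sigma$ is $Q_{\varphi(\sigma)}$. For every $a$ and every smooth $f$ such that $f$ and $\nabla f$ have polynomial growth,
\[
\Var_{Q_a}f\le E_{Q_a}|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
The first statement is Bayes' formula. Since $F$ is convex, the negative logarithm of the density in \eqref{Qa} has Hessian at least $\mathrm{Id}$. The second statement is then the Brascamp--Lieb inequality \cite{BL}.
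\end{proof}

We use two standard facts about Gaussian polynomials; see \cite{Jan}. First, on Hilbert-valued polynomials of bounded degree, all $L^p$ norms with $1\le p<\infty$ are equivalent, with constants independent of the dimensions. Second, for $A\in\mathcal E\otimes\Sym^r$ and $B\in\mathcal E'\otimes\Sym^s$, the product formula reads
\begin{equation}\label{product}
I(A)\otimes I(B)=\sum_{l=0}^{\min(r,s)}c_{r,s,l}\,I(A\odot_lB).
\end{equation}
Here $A\odot_lB$ is obtained by contracting $l$ pairs of $\R^n$ indices and symmetrizing the remaining ones. The constants are positive and depend only on $r,s,l$, and $|A\odot_lB|\le|A||B|$.

Let $V\in\mathcal E\otimes\mathcal E'\otimes\Sym^k$, so that $I(V)$ is a random matrix. Put
\[
\|V\|_*=\max_{0\le r\le k}\sup\bigl\{\ip{V}{A\otimes B}:
A\in\mathcal E\otimes(\R^n)^{\otimes r},\ B\in\mathcal E'\otimes(\R^n)^{\otimes(k-r)},\ |A|=|B|=1\bigr\}.
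\]
Since $V$ is symmetric in its $\R^n$ indices, we may restrict $A$ and $B$ to be symmetric in theirs.

\begin{lemma}\label{lem2}
We have $E\|I(V)\|_{\op}^4\le C_k\|V\|_*^2|V|^2$.
\end{lemma}

\begin{proof}
Let $W=I(V)$. Then $\|W\|_\op^4\le|W^TW|^2$. Apply \eqref{product} to $W\otimes W$ and contract the two $\mathcal E$ indices. Before symmetrization, the $l$th kernel of $W^TW$ is $V_l^TV_l$. Here $V_l$ is $V$ viewed as a matrix whose rows are indexed by $\mathcal E\otimes(\R^n)^{\otimes l}$. The norm of this kernel is at most $\|V_l\|_\op|V|\le\|V\|_*|V|$.
\end{proof}

\begin{lemma}\label{lem3}
Let $U\in\cR_k$ and $U'\in\cR_l$, and put $u'=I(U')$. The following limits hold in $L^2$.
\begin{enumerate}
\item[(a)] For $0\le t\le1$, $\ip{u(g^1)}{u'(g^2)}\to\mathbf 1_{k=l}\,t^k\ip{U}{U'}$. This also holds in every $L^p$ with $p<\infty$.
\item[(b)] If $\rho$ is a function of $(\sigma^1,g^1)$ with values in the unit ball of $\cH$, then $\ip{\rho}{u(g^2)}-t^k\ip{\rho}{u(g^1)}\to0$. The same holds with the two systems exchanged.
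\item[(c)] $X_{j,U}-x_{j,U}(\sigma^j)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge1$, the Jacobian of $u$ is $Du=\sqrt k\,I(U)$, where $U$ is now viewed as an element of $\cH\otimes\R^n\otimes\Sym^{k-1}$. Regularity says exactly that $\|U\|_*\to0$ for this view. Lemma \ref{lem2} gives
\begin{equation}\label{jac}
E\|Du(g)\|_\op^4\to0,
\end{equation}
which is trivial for $k=0$. Write $g^2=tg^1+\sqrt{1-t^2}\,z$, where $z$ is a standard Gaussian vector independent of $(\sigma^1,g^1)$.

In (a), the mean is given by \eqref{noise}. The gradient with respect to $(g^1,z)$ has norm at most $\|Du(g^1)\|_\op|u'(g^2)|+\|Du'(g^2)\|_\op|u(g^1)|$. It tends to zero in $L^2$ by \eqref{jac}, so the Gaussian Poincar\'e inequality applies. Convergence in $L^p$ follows because the degree is bounded.

In (b), condition on $(\sigma^1,g^1)$. The conditional mean of $\ip{\rho}{u(g^2)}$ is $t^k\ip{\rho}{u(g^1)}$. By the Poincar\'e inequality in $z$, the expected conditional variance is at most $E\|Du(g)\|_\op^2$.

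In (c), Lemma \ref{lem1} gives $E\Var(X_{j,U}\mid\sigma^j)\le E\|Du(g^j)\|_\op^2$. The unconditional law of $g^j$ is standard Gaussian, so \eqref{jac} applies.
\end{proof}

\section{Proof of Proposition \ref{prop1}}\label{sec4}

We first prove the trace bound. Let $U_1,\dots,U_m$ be orthonormal in $\bigoplus_k\cR_k$, each lying in one summand. By Lemma \ref{lem3}(a) with $t=1$, the Gram matrix $\mathsf G=(\ip{u_a(g)}{u_b(g)})_{a,b\le m}$ tends to the identity in every $L^p$. Since $|\psi_j|\le1$, we have $\sum_aX_{j,U_a}^2\le\|\mathsf G\|_\op$. Hence
\begin{equation}\label{trace}
\sum_{a\le m}q(U_a)\le2 .
\end{equation}
So $q$ is of trace class on each $\cR_k$. From now on $(U_a)$ is the family in the statement. The form $q$ vanishes on every element of $\cR_k$ that is orthogonal to this family. By Lemma \ref{lem3}(c), we may replace $x_{j,U}(\sigma^j)$ by $X_{j,U}$ in \eqref{q} and in \eqref{expansion}.

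Fix $j$, omit it from the notation, and write $X_a=X_{U_a}$. Define
\[
\psi^{(m)}=\psi(\sigma)-\sum_{a\le m}X_au_a(g).
\]
We regard $\psi^{(m)}$ as an element of the ultraproduct of the spaces of square integrable $\cH$-valued functions of $(\sigma,g)$. Each $X_a$ is bounded in every $L^p$, because $|X_a|\le|u_a|$. Since $\mathsf G\to\mathrm{Id}$, for $m<m'$ we have
\[
\lim E|\psi^{(m)}-\psi^{(m')}|^2=\sum_{m<a\le m'}\lim EX_a^2 .
\]
By \eqref{trace}, the sequence $\psi^{(m)}$ is Cauchy. Call its limit $\rho$.

With $X=(X_a)_{a\le m}$, we have
\[
|\psi^{(m)}|^2=|\psi|^2-|X|^2+X^T(\mathsf G-\mathrm{Id})X ,
\]
so $(|\psi^{(m)}|-1)_+\to0$ in $L^2$. Pointwise projection onto the unit ball of $\cH$ is a contraction of the ultraproduct. It fixes every $\psi^{(m)}$, and hence fixes $\rho$. We may therefore represent $\rho$ by functions of $(\sigma,g)$ with $|\rho|\le1$.

The next lemma shows that $\rho$ is orthogonal to every polynomial, whether regular or not.

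\begin{lemma}\label{lem4}
For every $k$ and every $U\in\cK_k$, we have $\ip{\rho}{u(g)}\to0$ in $L^2$.
\end{lemma}

\begin{proof}
These variables are bounded in $L^4$, so it is enough to prove convergence in $L^1$. The elements $U$ with the stated property form a closed subspace of $\cK_k$.

First let $U$ be regular, and put $U^{(m)}=U-\sum_{a\le m}\ip{U}{U_a}U_a$. Only indices with $k_a=k$ contribute to this sum. By Lemma \ref{lem3}(a),
\[
\ip{\psi^{(m)}}{u}-X_{U^{(m)}}\to0\qquad\text{in }L^2 .
\]
Consequently
\[
\lim E|\ip{\rho}{u}|\le q(U^{(m)})^{1/2}+|U|\lim\bigl(E|\rho-\psi^{(m)}|^2\bigr)^{1/2}.
\]
Both terms vanish as $m\to\infty$. This proves the lemma for regular $U$, and in particular for $k=0$.

Now assume the lemma for all degrees below $k$. Let $U=A\odot_0B$, with bounded $A\in\cH\otimes\Sym^r$ and $B\in\Sym^{k-r}$, where $r<k$. By \eqref{product}, $u$ is a constant multiple of $I(B)I(A)$, plus polynomials of lower degree with bounded kernels. By induction, $\ip{\rho}{I(A)}\to0$ in $L^2$, so $I(B)\ip{\rho}{I(A)}\to0$ in $L^1$. The terms of lower degree are also covered by induction.

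By definition, $\cR_k$ is the orthogonal complement in $\cK_k$ of all such elements $A\odot_0B$. Together with $\cR_k$ they span a dense subspace of $\cK_k$, and the lemma follows.
\end{proof}

We restore the index $j$, and write $\rho_j$ for the remainder of the $j$th system. The next lemma is the only place where $t<1$ is needed.

\begin{lemma}\label{lem5}
If $0\le t<1$, then $E\ip{\rho_1}{\rho_2}^2\to0$.
\end{lemma}

\begin{proof}
Let $M_j(g^j)=E[\rho_j\otimes\rho_j\mid g^j]$, and expand $M_j=\sum_kI(V_{j,k})$ with $V_{j,k}\in\cH\otimes\cH\otimes\Sym^k$. Since $|M_j|\le1$, we have $\sum_k|V_{j,k}|^2\le1$. By conditional independence and \eqref{noise},
\[
E\ip{\rho_1}{\rho_2}^2=\sum_kt^k\ip{V_{1,k}}{V_{2,k}}
\le\sum_{k<K}|V_{1,k}|+t^K
\]
for every $K$. It remains to show that $|V_{1,k}|\to0$ for each $k$.

We omit $j=1$ and use induction on $k$. Let $A\in\cH\otimes\Sym^r$ and $B\in\cH\otimes\Sym^{k-r}$ be bounded, with $0\le r\le k$. Lemma \ref{lem4} gives
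\[
E\ip{M}{I(A)\otimes I(B)}=E\ip{\rho}{I(A)}\ip{\rho}{I(B)}\to0 .
\]
By \eqref{product}, the left side equals $c_{r,k-r,0}\ip{V_k}{A\otimes B}$, plus inner products of bounded kernels with $V_l$ for $l<k$. The latter tend to zero by induction. Choosing $A$ and $B$ optimally for each $N$, we obtain $\|V_k\|_*\to0$. Lemma \ref{lem2} now yields
\[
|V_k|^2=E\ip{M}{I(V_k)}=E\ip{\rho}{I(V_k)\rho}\le E\|I(V_k)\|_\op\to0 . \qedhere
\]
\end{proof}

To finish the proof of the proposition, write
\[
\psi_j(\sigma^j)=\rho_j+\sum_{a\le m}X_{j,a}u_a(g^j)+\eta_{j,m},
\qquad \lim_{m\to\infty}\lim_NE|\eta_{j,m}|^2=0 .
\]
Dropping the terms $\eta_{j,m}$ changes $R$ by an amount whose limiting $L^1$ norm vanishes as $m\to\infty$. Expand the remaining inner product for fixed $m$. The term $\ip{\rho_1}{\rho_2}$ tends to zero by Lemma \ref{lem5}. The terms $X_{2,a}\ip{\rho_1}{u_a(g^2)}$ and $X_{1,a}\ip{u_a(g^1)}{\rho_2}$ tend to zero in $L^1$, by Lemmas \ref{lem3}(b) and \ref{lem4}. Finally, Lemma \ref{lem3}(a) gives
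\[
\sum_{a,b\le m}X_{1,a}X_{2,b}\ip{u_a(g^1)}{u_b(g^2)}-\sum_{a\le m}t^{k_a}X_{1,a}X_{2,a}\to0
\]
in $L^1$. This proves \eqref{expansion}. \qed

\section{Proof of Proposition \ref{prop2}}\label{sec5}

We use the following form of the basic estimate for quasirandom groups \cite{Gow}. Below, $d\gamma$ is the Haar probability measure.

\begin{lemma}\label{lem6}
Let $\Gamma$ act orthogonally on a Hilbert space. Let $f$ lie in a finite-dimensional invariant subspace all of whose irreducible constituents have dimension at least $D$. Then for every vector $e$,
\[
\int\ip{\gamma f}{e}^2\,d\gamma\le\frac{|f|^2|e|^2}{D}.
\]
\end{lemma}

\begin{proof}
The operator $\int\gamma f\otimes\gamma f\,d\gamma$ is nonnegative, commutes with $\Gamma$, and has trace $|f|^2$. Each of its positive eigenvalues has multiplicity at least $D$. Its norm is therefore at most $|f|^2/D$.
\end{proof}

Every sequence $\gamma=(\gamma_N)$ with $\gamma_N\in\Gamma_N$ acts orthogonally on $\cK_k$. It maps product tensors to product tensors, so it preserves $\cR_k$. It preserves $q$ by \eqref{equiv}. Let $\mathcal V\subset\cR_k$ be an eigenspace of $q$ with positive eigenvalue. By Proposition \ref{prop1}, $\mathcal V$ has finite dimension, and it is invariant under every such $\gamma$.

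Fix $j$, and let $P_j$ be the law of $\sigma^j$. It has a positive invariant density with respect to $\nu_j$, so $L^2(P_j)$ and $L^2(\nu_j)$ are isomorphic representations. For a kernel $U$, let
\[
f_U=x_{j,U}-\int x_{j,\gamma U}\,d\gamma .
\]
For each $N$, the map $U\mapsto f_U$ is an equivariant linear contraction from $\cH\otimes\Sym^k$ to $L^2(P_j)$. Its image contains no nonzero invariant vector. All irreducible constituents of the image therefore have dimension at least $D_N(k)$.

In the ultraproduct of the spaces $L^2(P_j)$, the elements $f_U$ with $U\in\mathcal V$ form a finite-dimensional subspace, which is invariant under every sequence $\gamma$. Let $e_1,\dots,e_r$ be an orthonormal basis of it, and let $U\in\mathcal V$. By Lemma \ref{lem6} and \eqref{Q}, we can choose $\gamma_N$ so that $\sum_{i\le r}\ip{\gamma_Nf_U}{e_i}^2\to0$. But this limit is $|\gamma f_U|^2=|f_U|^2$. Hence $f_U=0$ in the ultraproduct.

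It follows that for every sequence $\gamma$ and for $j=1,2$,
\[
x_{j,\gamma U-U}=\gamma f_U-f_U=0 .
\]
So $q(\gamma U-U)=0$. Since $\gamma U-U\in\mathcal V$ and $q$ is positive definite on $\mathcal V$, we conclude that $\gamma U=U$. Now choose $\gamma_N$ to maximize $|\gamma_NU_N-U_N|$. We obtain $\max_{\gamma\in\Gamma_N}|\gamma U_N-U_N|\to0$. The invariant kernels $\int\gamma U_N\,d\gamma$ therefore represent $U$. \qed

\section{Proof of Proposition \ref{prop3}}\label{sec6}

We split an invariant kernel into a connected and a disconnected part. The disconnected part is small by regularity. The connected part gives a function of $\sigma$ that is continuous in $L(\sigma)$, uniformly in $N$. In this section, $C$ denotes constants that depend on $k$, $f$ and the fixed data of the model, but not on $N$ or $\nu$.

The coordinates of $\R^n$ are indexed by $e=(i_1,\dots,i_p;\ell)$. We say that $e$ \emph{involves} the sites $i_1,\dots,i_p$. Put $b_e=N^{-(p-1)/2}\max|f_{p,\ell}|$. Then
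\begin{equation}\label{local}
|\varphi_e|\le b_e,\qquad|\partial_eF|\le b_e,\qquad
\sum_{e\text{ involves }i}b_e^2\le C\quad\text{for every site }i .
\end{equation}
Choose the metric $d$ on $S$ so that the distance between two different spaces $S_s$ is at least the diameter of each of them. Write $d(\sigma,\sigma')=\sum_id(\sigma_i,\sigma_i')$. Since $S$ is bounded and the $f_{p,\ell}$ are Lipschitz,
\begin{equation}\label{philip}
|\varphi(\sigma)-\varphi(\sigma')|^2\le C\,d(\sigma,\sigma').
\end{equation}

We begin with the derivatives of the measures \eqref{Qa}. The proof iterates the Poincar\'e inequality, as in \cite{KS}.

\begin{lemma}\label{lem7}
For $m\ge1$ and every function $\Phi$ of polynomial growth,
\[
|\nabla_a^mE_{Q_a}\Phi|\le m!\,(\Var_{Q_a}\Phi)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $A_m(g)=\nabla_z^m\exp(z\cdot g-\Lambda(a+z)+\Lambda(a))|_{z=0}$. Then $A_0=1$, $E_{Q_a}A_m=0$ for $m\ge1$, and $\nabla_a^mE_{Q_a}\Phi=E_{Q_a}[\Phi A_m]$. For $T\in\Sym^m$ we have $\partial_e\ip{T}{A_m}=m\ip{T(e,\cdot)}{A_{m-1}}$. Lemma \ref{lem1} and induction give $E_{Q_a}\ip{T}{A_m}^2\le(m!)^2|T|^2$. Now apply the Cauchy--Schwarz inequality to $\operatorname{Cov}_{Q_a}(\Phi,\ip{T}{A_m})$.
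\end{proof}

Define the tensors
\[
\kappa_r(a)=\nabla_z^r\bigl(\Lambda(a+z)-|z|^2/2\bigr)\big|_{z=0},\qquad r\ge1 .
\]
Since $E_{Q_a}e^{z\cdot g-|z|^2/2}=\exp(\Lambda(a+z)-\Lambda(a)-|z|^2/2)$, we have
\begin{equation}\label{cumulant}
E_{Q_a}H_k(g)(e_1,\dots,e_k)=\sum_\pi\prod_{B\in\pi}\kappa_{|B|}(a)\bigl((e_l)_{l\in B}\bigr),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,k\}$.

\begin{lemma}\label{lem8}
Let $1\le r\le k$. For every configuration $\sigma$ and every site $i$, the sum of the squares of those entries of $\kappa_r(\varphi(\sigma))$ whose index involves $i$ is at most $C$. Moreover,
\[
|\kappa_r(\varphi(\sigma))-\kappa_r(\varphi(\sigma'))|^2\le C\,d(\sigma,\sigma').
\]
\end{lemma}

\begin{proof}
Integration by parts gives $\nabla\Lambda(a)=E_{Q_a}g=a-E_{Q_a}\nabla F$. So $|\kappa_1(\varphi(\sigma))(e)|\le2b_e$. For $r\ge2$ it gives $\kappa_r(a)(e,\cdot)=-\nabla_a^{r-1}E_{Q_a}\partial_eF$, and then Lemma \ref{lem7} yields
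\[
\sum_{e_2,\dots,e_r}\kappa_r(a)(e,e_2,\dots,e_r)^2\le((r-1)!)^2b_e^2 .
\]
The first claim follows from the symmetry of $\kappa_r$ and \eqref{local}.

The derivative of $\kappa_r(a)$ in a direction $v$ is $\nabla_a^rE_{Q_a}[v\cdot g]$. By Lemmas \ref{lem7} and \ref{lem1}, its norm is at most $r!\,|v|$. The second claim follows from \eqref{philip}.
\end{proof}

The entries of a kernel in $\cH\otimes\Sym^k$ are indexed by $(i,e_1,\dots,e_k)$. Consider the hypergraph whose edges are $\{i\}$ and the sets of sites involved in $e_1,\dots,e_k$. Call the index \emph{connected} if this hypergraph is connected. Write $U=U^c+U^d$ for the restrictions of $U$ to the connected and the disconnected indices. Both are symmetric, and both are invariant if $U$ is.

\begin{lemma}\label{lem9}
For every kernel $U\in\cH\otimes\Sym^k$,
\[
|x_{U^c}(\sigma)-x_{U^c}(\sigma')|^2\le C|U|^2\,d(\sigma,\sigma')/N .
\]
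\end{lemma}

\begin{proof}
By Lemma \ref{lem1}, $x_{U^c}(\sigma)=(k!\,N)^{-1/2}\ip{U}{y(\sigma)}$, where $y(\sigma)$ is the restriction to connected indices of the tensor
\[
f(\sigma_i)\,E_{Q_{\varphi(\sigma)}}H_k(g)(e_1,\dots,e_k).
\]
It suffices to prove that $|y(\sigma)-y(\sigma')|^2\le C\,d(\sigma,\sigma')$.

By \eqref{cumulant}, this tensor is a sum of a bounded number of products. Each product has the factor $(f(\sigma_i))_i$ and one factor $\kappa_{|B|}$ for each block $B$. All these factors satisfy both bounds of Lemma \ref{lem8}; for the first factor this is clear. By telescoping, it is enough to bound a product in which one factor is replaced by its difference $\Delta$ between $\sigma$ and $\sigma'$, and each other factor is evaluated at $\sigma$ or $\sigma'$.

For a connected index, we can order the factors, starting with $\Delta$, so that each later factor involves a site of an earlier one. There are at most $k!$ orders. Fix one, and sum the squared product over the indices compatible with it, from the last factor to the first. At each step the earlier factors involve at most $kp_0+1$ sites, so the sum over the current factor is at most $C$ by Lemma \ref{lem8}. What remains at the end is $|\Delta|^2\le C\,d(\sigma,\sigma')$.
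\end{proof}

\begin{lemma}\label{lem10}
If $U\in\cR_k$ is represented by invariant kernels, then $|U^d|\to0$.
\end{lemma}

\begin{proof}
The number of $\Gamma$-orbits of indices is bounded in $N$. Write $U=\sum_Oc_O|O|^{-1/2}\mathbf 1_O$, where the sum is over these orbits. We show that $c_O\to0$ for a disconnected orbit $O$.

Split an index in $O$ into the component containing $i$ and the rest. The second part contains at least one of the $e_l$. Let $O_1$ and $O_2$ be the orbits of the two parts. After a permutation of the positions $1,\dots,k$, the orbit $O$ consists of the pairs in $O_1\times O_2$ that have no site in common. Every species has at least $\lambda N$ sites, so these pairs make up a fraction $1-O(1/N)$ of $O_1\times O_2$. By the Cauchy--Schwarz inequality on the other pairs,
\[
\bigl\langle U,\ |O_1|^{-1/2}\mathbf 1_{O_1}\otimes|O_2|^{-1/2}\mathbf 1_{O_2}\bigr\rangle
=c_O+O(|U|N^{-1/2}).
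\]
The left side is unchanged if each of the two factors is symmetrized. It therefore tends to zero by regularity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
By Lemma \ref{lem10}, $E\,x_{U^d}(\sigma)^2\le|U^d|^2\to0$. It remains to treat $x_{U^c}$, which is $\Gamma$-invariant by \eqref{equiv}.

Let $W_1$ be the Wasserstein distance on $(S,d)$. For two empirical measures it is attained by a matching. By our choice of $d$, this matching can be taken to preserve the species. Hence
\[
\min_{\gamma\in\Gamma}d(\gamma\sigma,\sigma')=N\,W_1(L(\sigma),L(\sigma')).
\]
Let $\sigma'$ be an independent copy of $\sigma$, with independent disorder. Invariance and Lemma \ref{lem9} give
\[
2\Var x_{U^c}(\sigma)=E\bigl(x_{U^c}(\sigma)-x_{U^c}(\sigma')\bigr)^2
\le C|U|^2\,E\,W_1(L(\sigma),L(\sigma')).
\]
The $1$-Lipschitz functions on $S$ that vanish at a given point form a compact set in the uniform norm. Since $L(\sigma)$ is self-averaging, the right side therefore tends to zero.
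\end{proof}

\end{document}
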